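\documentclass{amsart}
\usepackage[a4paper,centering,textwidth=155mm]{geometry}
\usepackage{amssymb}

\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\Lie}{Lie}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\PGO}{PGO}
\DeclareMathOperator{\Orth}{O}
\DeclareMathOperator{\cl}{cl}
\DeclareMathOperator{\cores}{cor}
\DeclareMathOperator{\res}{res}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\disc}{disc}
\DeclareMathOperator{\Pf}{Pf}
\DeclareMathOperator{\charac}{char}

\newcommand{\TT}{\mathcal{T}}
\newcommand{\GG}{\mathcal{G}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\Gqs}{G_{\mathrm{qs}}}
\newcommand{\Gsc}{\widetilde G_{\mathrm{qs}}}
\newcommand{\red}{\mathrm{red}}
\newcommand{\Fbar}{\overline F}
\newcommand{\fg}{\mathfrak{g}}
\newcommand{\fh}{\mathfrak{h}}
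\newcommand{\fm}{\mathfrak{m}}
\newcommand{\fd}{\mathfrak{d}}
\newcommand{\fc}{\mathfrak{c}}
\newcommand{\ft}{\mathfrak{t}}
\newcommand{\fp}{\mathfrak{p}}
\newcommand{\fsl}{\mathfrak{sl}}
\newcommand{\fso}{\mathfrak{so}}

\newtheorem{prop}{Proposition}[section]
\newtheorem{corol}[prop]{Corollary}
\newtheorem{thm}[prop]{Theorem}
\newtheorem{lemma}[prop]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[prop]{Definition}
\numberwithin{equation}{section}

\begin{document}

\title{Reduced Trialitarian Algebras}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
A trialitarian algebra over a field $F$ has an underlying algebra of
degree~$8$ with quadratic pair over a cubic extension of $F$. Call the
trialitarian algebra reduced if its mod~$3$ Rost invariant vanishes. We
prove that reduced trialitarian algebras are classified by their underlying
algebras with quadratic pair, and we determine which of these occur. The
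field, its characteristic and the Schur index are arbitrary. Over fields
without $3$-torsion in degree~$3$ cohomology, this classifies all groups of
trialitarian type $\mathsf D_4$ in classical terms. Serre's Conjecture~II
for these groups is a consequence.
\end{abstract}

\maketitle

\section*{Introduction}

An adjoint group of trialitarian type $\mathsf D_4$ over a field $F$ is the
automorphism group of a trialitarian algebra \cite[\S\S43--44]{BoI}. This
object consists of a separable cubic extension $L/F$, a central simple
$L$-algebra $E$ of degree~$8$ with a quadratic pair $(\sigma,f)$, and an
isomorphism between the Clifford algebra of $(E,\sigma,f)$ and a conjugate of
$E$. Over the Galois closure of $L$ it becomes a trialitarian triple, and
Barry--Tignol \cite{BT} have made the cyclic symmetry of such triples
explicit. The classification over $F$ is a descent problem along $L/F$: how
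far does the classical object $(E,\sigma,f)$ determine the group, and which
$(E,\sigma,f)$ occur?

There is one visible obstruction. Albert division algebras yield anisotropic
groups that become quasi-split over $L$, and these are detected by the
mod~$3$ part $g_3$ of the Rost invariant. We call a group \emph{reduced} if
$g_3$ vanishes, or equivalently if the group becomes quasi-split over an
extension of degree prime to~$3$. The main result of this paper solves the
descent problem for reduced groups:
\begin{quote}
\emph{Two reduced trialitarian algebras are isomorphic if and only if their
underlying algebras with quadratic pair are isomorphic. Every $(E,\sigma,f)$
whose Clifford algebra is isomorphic to its conjugate underlies a reduced
trialitarian algebra.}
\end{quote}
See Theorems~\ref{thm:main} and~\ref{thm:algebras}. No compatibility is
required of the isomorphism in the second sentence. In particular, every
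trialitarian algebra has a unique reduced model, as Albert algebras do by
Petersson--Racine \cite{PR}. We do not settle whether two groups with the
same underlying algebra and the same \emph{nonzero} $g_3$ are isomorphic.

The classification results known to us restrict either the group or the
field. Garibaldi \cite{Ga1} treats isotropic groups, and Knus--Tignol
\cite{KT} treat groups of type ${}^3\mathsf D_4$ with an outer automorphism of
order~$3$. Allison \cite{Al} treats number fields, and
Bing\"ol--Qu\'eguiner-Mathieu \cite{BQ} study triples over fields with
$I^3=0$. The closest result over arbitrary fields is that the Rost invariant
has trivial kernel for quasi-split trialitarian groups \cite[(40.16)]{BoI},
\cite{Ga2}, \cite{Ch}. It gives the uniqueness statement above when one of
the two groups is quasi-split, and we use it. For Serre's Conjecture~II, the
published results on trialitarian groups over general fields of
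cohomological dimension~$2$ require $E$ to have small index; see
\cite{Gi1,Gi2}. Corollary~\ref{cor:serre} has no such hypothesis.

A regular element of the Lie algebra defines a cohomology class of a torus,
which has a $2$-primary and a $3$-primary part. In \S\ref{sec:descent} we
prove the theorem for groups that have a regular element with trivial
$3$-primary part. The tool is a dihedral variant of the norm map of Shintani
and Kottwitz \cite{Kot}. As in Gille's work \cite{Gi1}, we combine it with
Bruhat--Tits theory and torsors on the affine line.

It remains to show that every reduced group has such an element. The key
fact is that, in characteristic zero, a reduced group acquires a Chevalley
involution over a single quadratic extension. This is a trialitarian
counterpart of Rowen's theorem that a division algebra of degree~$8$ and
exponent~$2$ has a quadratic subfield \cite{Ro}, \cite{BGT}. To find the
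quadratic extension, we map the group into an isotropic group of type
$\mathsf E_7$ in \S\ref{sec:E7}. A long root vector then gives a rational
point on a cubic surface, and the extension is the field of the two
asymptotic directions at that point. Section~\ref{sec:class} assembles the
proof and gives the applications.

\tableofcontents

\section{Forms and their regular elements}
\label{sec:forms}

This section fixes the terminology and introduces the cohomology class of a
regular element. Throughout the paper, $L/F$ is a separable cubic field
extension with discriminant algebra $\Delta$. We put $M=L\otimes_F\Delta$.
This is a Galois $F$-algebra with group $S_3=\langle\rho,\tau\rangle$, where
$\rho$ has order~$3$ and $L=M^\tau$.

\subsection{Forms}

Let $G_0$ be the split adjoint group of type $\mathsf D_4$, let $\fg_0$ be its
Lie algebra, and let $V_1$, $V_2$, $V_3$ be the $8$-dimensional fundamental
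representations of its simply connected cover. Twisting a pinning of $G_0$ by
$L$ gives a quasi-split group $\Gqs$, with simply connected cover $\Gsc$.

A \emph{form} over an $F$-algebra or $F$-scheme $R$ is a $\Gqs$-torsor over
$R$, and we write $\TT(R)=H^1(R,\Gqs)$. We denote a form by its automorphism
group $G$. Thus $G$ is an adjoint group of type $\mathsf D_4$ in whose Dynkin
diagram the three ends are identified with $\Spec(L\otimes R)$, and
isomorphisms of forms respect this identification. Over a field, the trivial
form is the only quasi-split one.

Forms over $F$ correspond to the twisted forms of the split trialitarian
algebra that have center $L$. Twisting
$\End V_1\times\End V_2\times\End V_3$ gives the \emph{underlying algebra}
$(E,\sigma,f)$ of $G$. It is central simple over $L$, its Clifford algebra has
center $M$, and $G_L=\PGO^+(E,\sigma,f)$.

\begin{definition}
A form over $L$ is \emph{stable} if its two pull-backs to $L\otimes_FL$ are
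isomorphic. A form over a field is \emph{reduced} if it becomes quasi-split
over a finite extension of degree prime to~$3$.
\end{definition}

Forms that come from $F$ are stable, and reduced forms stay reduced under
field extensions.

\subsection{The mod $3$ invariant}

Let $K$ be an extension of $F$ such that $L\otimes K$ is a field. The maps
\begin{equation}
\label{eq:kernels}
H^1(K,\Gsc)\to\TT(K)\qquad\text{and}\qquad
r\colon H^1(K,\Gsc)\to H^3\bigl(K,\mathbb Q/\mathbb Z(2)\bigr)
\end{equation}
have trivial kernel. For the first, this is because the center of $\Gsc$ lies
in a quasi-trivial torus. For the Rost invariant $r$ it is proved, in every
characteristic, in \cite{Ga2}.

The Tits class of a form $G$ over $F$ is killed by~$2$. Hence $G$ lifts to
some $\xi\in H^1(F',\Gsc)$ over a separable extension $F'$ of degree prime
to~$3$. Two lifts differ by a class of the center, so they agree after a
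further extension of degree prime to~$3$. The $3$-primary part of $r(\xi)$ is
therefore independent of the lift, and the same holds over every extension of
$F'$. Its two pull-backs to $F'\otimes F'$ are thus equal. By corestriction
it comes from a unique class
\[
g_3(G)\in H^3\bigl(F,\mathbb Q_3/\mathbb Z_3(2)\bigr).
\]

\begin{prop}
\label{prop:g3}
Let $G$ be a form over $F$.
\begin{enumerate}
\item[(a)] $G$ is reduced if and only if $g_3(G)=0$.
\item[(b)] If $G$ is reduced and $G_L$ is quasi-split, then $G$ is
quasi-split.
\item[(c)] If $G$ is reduced and $\charac F\ne2$, then $G$ becomes quasi-split
over a finite tower of quadratic extensions.
\end{enumerate}
\end{prop}

\begin{proof}
(a) The class $g_3(G)$ vanishes if and only if $r(\xi)$ dies over an
extension of degree prime to~$3$. By \eqref{eq:kernels}, this means that $G$
becomes trivial over such an extension.

(b) The Tits class dies over $L$, so it is trivial and $G$ lifts to some
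$\xi$ over $F$. By \eqref{eq:kernels}, $\xi$ dies over $L$ and over an
extension of degree prime to~$3$. Hence $r(\xi)=0$, and $\xi$ is trivial.

(c) We may assume that $F$ is quadratically closed. A quadratic form in $n$
variables over $F$ then vanishes on a subspace of dimension
$\lfloor n/2\rfloor$, so three forms in nine variables have a common
nontrivial zero. Hence every ternary form over $L$ is isotropic. All
quaternion algebras over $L$ therefore split, so $E$ splits by Merkurjev's
theorem, and $\sigma$ is adjoint to a form of Witt index at least~$3$. Thus
$G_L$ is quasi-split, and (b) applies.
\end{proof}

\subsection{The class of a regular element}

\emph{From here to the end of \S\ref{sec:E7}, we assume $\charac F=0$.} The
word ``regular'' means regular semisimple.

All forms have the same adjoint quotient $\chi\colon\Lie G\to\fc$. Let
$\fc^\circ\subset\fc$ be the image of the regular elements. The principal
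$\fsl_2$-triple of the pinning is $S_3$-invariant, so it defines a Kostant
section $\kappa\colon\fc\to\Lie\Gqs$ over $F$; see \cite{Kos}. The centralizers
$J_a$ of $\kappa(a)$, for $a\in\fc^\circ$, form a torus $J$ over $\fc^\circ$.

Fix $a\in\fc^\circ(R)$, and consider pairs $(G,X)$ where $G$ is a form over
$R$ and $X\in\Lie G$ satisfies $\chi(X)=a$. Every such pair is \'etale-locally
isomorphic to $(\Gqs,\kappa(a))$, whose automorphism group is $J_a$. The
pairs are therefore classified by a class
\[
\cl(G,X)\in H^1(R,J_a).
\]
For $\xi\in H^1(R,J_a)$, we write $G[\xi]$ for the form in the pair with
class $\xi$.

\begin{definition}
A form $G$ over a field is \emph{strongly reduced} if $4\cl(G,X)=0$ for some
regular $X\in\Lie G$.
\end{definition}

\begin{lemma}
\label{lem:exp}
Let $K/F$ be a field extension and $a\in\fc^\circ(K)$. The group
$H^1(L\otimes K,J_a)$ is killed by~$4$, and $H^1(K,J_a)$ is killed by~$12$.
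Strongly reduced forms are reduced.
\end{lemma}

\begin{proof}
Over a field containing $L$ we have $\Gqs=\PGO^+(q)$ for some quadratic form
$q$. The inverse image $J'$ of $J_a$ in $\Orth^+(q)$ is a Weil restriction of
the norm-one torus of a quadratic \'etale algebra, so its $H^1$ is killed
by~$2$. Squaring on $J_a$ factors through $J'$. This gives the first claim,
and the second follows by corestriction.

A class killed by~$4$ dies over the fixed field of a $3$-Sylow subgroup of
the splitting group of $J_a$. This field has degree prime to~$3$.
\end{proof}

\subsection{Chevalley involutions}

The Weyl group of $\mathsf D_4$ contains $-1$. So for regular $X$ the variety
\[
C(G,X)=\{\theta\in G\mid\Ad(\theta)X=-X\}
\]
is a torsor under the centralizer of $X$, which is $J_{\chi(X)}$. An element
of $G$ that lies in such a variety over an algebraic closure is called a
\emph{Chevalley involution}. These elements have order~$2$ and form one
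geometric conjugacy class. The $(-1)$-eigenspace $\fp_\theta$ of such an
element has dimension~$16$.

\begin{lemma}
\label{lem:chev}
The class of $C(G,X)$ is $2\cl(G,X)$.
\end{lemma}

\begin{proof}
Let $\theta_0\in\Gqs(F)$ be the element of the pinned torus on which every
simple root has the value $-1$. The exponents $1,3,3,5$ are odd, so
$\theta_0$ acts by $-1$ on the Kostant slice. After twisting by a cocycle
$(t_\gamma)$ with values in $J_a$, the Galois element $\gamma$ sends
$\theta_0$ to $t_\gamma\theta_0t_\gamma^{-1}=t_\gamma^2\theta_0$.
\end{proof}

\begin{prop}
\label{prop:intersect}
If $G$ has a Chevalley involution over an extension $K/F$ of degree at
most~$2$, then $G$ is strongly reduced.
\end{prop}

\begin{proof}
By Lemma~\ref{lem:chev} and corestriction, it suffices to find a regular $X$
over $F$ such that $C(G,X)$ has a $K$-point. This is clear if $K=F$, so
assume $[K:F]=2$.

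For any two Chevalley involutions we have
$\dim(\fp_\theta\cap\fp_{\theta'})\ge16+16-28=4$. Suppose that $\theta$ inverts
the maximal torus $T$ and that $\theta'=t\theta t^{-1}$ for a general
$t\in T$. Then $\theta'\theta=t^2$, so $\fp_\theta\cap\fp_{\theta'}=\Lie T$.
The intersections thus form a vector bundle of rank~$4$ on a dense open set
of pairs, and they contain regular elements on a smaller dense open set.

Since $G(K)$ is dense in $R_{K/F}(G_K)$, we may conjugate the given involution
$\theta$ so that $(\theta,\overline\theta)$ lies in the latter set. The space
$\fp_\theta\cap\fp_{\overline\theta}$ is defined over $F$, so it contains a
regular element over $F$.
\end{proof}

\section{Descent along the cubic extension}
\label{sec:descent}

We prove in this section that every stable form comes from exactly one
strongly reduced form. The first subsection shows that reduced forms with a
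given restriction to $L$ cannot move in rational families. The second
collects what we need on $R$-equivalence. The third constructs a family that
joins any two solutions of the descent problem.

\subsection{Good reduction}

A form over a complete discretely valued field has \emph{good reduction} if
it extends to the valuation ring. The residue field in the next lemma is
arbitrary.

\begin{lemma}
\label{lem:local}
Suppose that $F$ is complete for a discrete valuation and that $L/F$ is
unramified. Let $G$ be a form over $F$ such that $G_L$ has good reduction.
Then $G$ has good reduction or $G_L$ is quasi-split.
\end{lemma}

\begin{proof}
The group $G$ splits over the maximal unramified extension $F^{\mathrm{nr}}$.
We use unramified descent for its building over that field; see
\cite[\S5]{BrT} and \cite[\S\S2--4]{Pr}. Put $\Gamma=\Gal(F^{\mathrm{nr}}/F)$
and $\Gamma'=\Gal(F^{\mathrm{nr}}/L)$. The affine diagram has a central node
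$c$ and four ends, which are the types of the hyperspecial vertices. Good
reduction means that the Galois group fixes a hyperspecial vertex.

The action of $\Gamma$ on the four ends, followed by $S_4\to S_3$, is its
action on the embeddings of $L$. The kernel of the latter action lies in
$\Gamma'$, so it fixes an end. It also acts through the normal four-group of
$S_4$, so it acts trivially. Hence $\Gamma$ fixes one end, say~$0$, and
permutes the ends $1,2,3$ transitively. We may assume that $\Gamma'$ is the
stabilizer of~$1$. By the fixed point theorem, $\Gamma$ stabilizes a facet.
Passing to a face, we may assume that its type is $\{0\}$, $\{1,2,3\}$ or
$\{c\}$.

In the first case, $G$ has good reduction.

In the second case, the vertex of type~$1$ defines a reductive model of
$G_L$. The facet defines a rational parabolic subgroup of the special fiber,
with Levi diagram $\{0,c\}$. The algebra with quadratic pair attached to the
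node~$0$ therefore has an isotropic ideal of reduced dimension~$3$. This
algebra is then split, and the special fiber is quasi-split. By Hensel's
lemma, $G_L$ is quasi-split.

In the third case, let $v$ be the fixed vertex. Its link is the join of four
conics, indexed by the ends. The maximal $\Gamma'$-stable facets are conjugate
under the $L$-points of the simply connected cover, so they all have the same
type. Since $\Gamma'$ fixes some hyperspecial vertex, it therefore fixes a
hyperspecial vertex $v'$ adjacent to $v$. If $v'$ has type~$0$, the conic of
index~$0$ has a point of odd degree, hence a rational point, and we are in
the first case. Otherwise the three conjugates of $v'$ lie in different
factors of the join. They span a $\Gamma$-stable facet of type $\{1,2,3\}$,
and we are in the second case.
\end{proof}

\begin{prop}
\label{prop:constant}
Let $\GG$ be a form over a nonempty open subset $U\subset\mathbb A^1_F$.
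Suppose that its generic fiber is reduced, and that over $L(t)$ this fiber
comes from $L$. Then the fibers of $\GG$ at the points of $U(F)$ are all
isomorphic.
\end{prop}

\begin{proof}
Let $K$ be the completion of $F(t)$ at a point of $\mathbb A^1\setminus U$.
Over $L\otimes K$, the form has good reduction. So $\GG_K$ has good reduction
if $L\otimes K$ has a factor $K$. If $L\otimes K$ is a field, the same
conclusion follows from Lemma~\ref{lem:local} and
Proposition~\ref{prop:g3}(b).

By patching, $\GG$ extends to $\mathbb A^1_F$. In characteristic zero, every
torsor over $\mathbb A^1_F$ under a connected reductive $F$-group comes from
$F$, by Raghunathan--Ramanathan \cite{RR}.
\end{proof}

\begin{corol}
\label{cor:red}
For a form $G$ over $F$, the form $G^\red=G[9\cl(G,X)]$ does not depend on the
regular element $X\in\Lie G$. It is strongly reduced, and
$G^\red_L\simeq G_L$. If $G$ is strongly reduced, then $G^\red\simeq G$.
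\end{corol}

\begin{proof}
By Lemma~\ref{lem:exp}, the class $9\cl(G,X)$ is killed by~$4$ and agrees
with $\cl(G,X)$ over $L$. The same holds over $F(t)$. So
Proposition~\ref{prop:constant} applies on the line joining two regular
elements. The last claim follows by choosing $X$ with $4\cl(G,X)=0$.
\end{proof}

\subsection{$R$-equivalence on projective similitudes}

Let $G_1=\PGO^+(E,\sigma)$ be a form over $L$, and put $H=(G_1)_M$. Let
$O\subset F(t)$ be the ring of functions that are regular at $0$ and~$1$. An
element of $H(M)$ is \emph{$R$-trivial} if it equals $h(1)$ for some
$h\in H(M\otimes O)$ with $h(0)=1$. These elements form a normal subgroup,
and we write $H(M)/R$ for the quotient. The following lemma uses only the
easy part of Merkurjev's computation of this group \cite{Me}.

\begin{lemma}
\label{lem:R}
The group $H(M)/R$ is abelian and killed by~$2$. For every $x\in H(M)$, the
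class of $x\,\tau(x)$ contains an element of $G_1(L)$.
\end{lemma}

\begin{proof}
Multipliers of similitudes define a homomorphism
$\mu\colon H(M)\to M^\times/M^{\times2}$. Its kernel is the image of
$\Orth^+(E_M,\sigma)$. That group is rational by the Cayley transform, so the
kernel consists of $R$-trivial elements. This proves the first claim.

The class $\mu(x\,\tau(x))$ is represented by a norm $\lambda\in L^\times$ of a
multiplier over $M$. By Scharlau's norm principle \cite[(12.21)]{BoI},
$\lambda$ is the multiplier of a similitude $g$ of $(E,\sigma)$. If $g$ is
improper, then $E$ is Brauer equivalent to the quaternion algebra
$(M,\lambda)$, by \cite[(13.38)]{BoI}. This algebra is split, so we can make
$g$ proper by multiplying it by a reflection. Now $g$ and $x\,\tau(x)$ have
the same image under $\mu$.
\end{proof}

\subsection{A dihedral norm map}

Assume now that $G_1$ is stable. Let $\mathcal A$ be the group of semilinear
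automorphisms of the form $H$ that lie over elements of $S_3$. Since
$L\otimes L=L\times M$, stability gives an exact sequence
\[
1\to H(M)\to\mathcal A\to S_3\to1.
\]
The form $G_1$ defines an involution $s\in\mathcal A$ over $\tau$. Choose an
involution $s'\in\mathcal A$ over $\tau'=\rho\tau\rho^{-1}$, for instance a
conjugate of $s$. Choose also $d\in\Delta^\times$ on which $S_3$ acts by the
sign character.

Let $B$ be the Killing form, and define $\pi\colon H\to\Lie H$ by
\[
B(\pi(c),Y)=\tr\bigl(\Ad(c)\ad(Y)\bigr).
\]
This map commutes with $\mathcal A$ and satisfies $\pi(c^{-1})=-\pi(c)$. Its
differential at~$1$ is the identity, and it maps each maximal torus into its
Lie algebra. For an $F$-algebra $R$ and $h\in H(M\otimes R)$, put
\[
s_h=hs'h^{-1},\qquad c_h=(ss_h)^3\in H(M\otimes R),\qquad X_h=d\,\pi(c_h).
\]
Both $s$ and $s_h$ invert $c_h$ and change the sign of $d$, so both fix $X_h$.
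Hence $X_h\in(\Lie G_1)\otimes_FR$. Moreover $\chi(X_h)$ is fixed by $\tau$ and
$\tau'$, so it lies in $\fc(R)$.

Let $\Omega\subset R_{M/F}(H)$ be the open subset where $X_h$ is regular. We
pull back $J$ along $h\mapsto\chi(X_h)$. The universal $X_h$ has a class
$\eta\in H^1(\Omega_L,J)$, and we define a form over $\Omega$ by
\[
\GG=G[3\cores_{L/F}\eta].
\]

\begin{lemma}
\label{lem:family}
For every field $K\supset F$ and every $h\in\Omega(K)$, the form $\GG_h$ is
strongly reduced, and it is isomorphic to $G_1$ over $L\otimes K$. For
$h\in\Omega(F)$, it depends only on the class of $h$ in $H(M)/R$.
\end{lemma}

\begin{proof}
The class $\eta_h$ is killed by~$4$ by Lemma~\ref{lem:exp}, so $\GG_h$ is
strongly reduced. The restriction of $\eta_h$ to $M\otimes K$ is
$S_3$-invariant, because $s$ and $s_h$ are semilinear automorphisms of the
pair $(H,X_h)$. As $L\otimes L=L\times M$, it follows that
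$\res\cores\eta_h=3\eta_h$. Hence $\res(3\cores\eta_h)=9\eta_h=\eta_h$.

Two points of $\Omega(F)$ in the same class are joined by a map from an open
subset of $\mathbb A^1$ to $\Omega$. Proposition~\ref{prop:constant} applies
to the pull-back of $\GG$.
\end{proof}

\begin{lemma}
\label{lem:special}
Let $G$ be a form over $F$ with $G_L=G_1$, and let
$\epsilon\colon S_3\to\mathcal A$ be the corresponding section, so that
$\epsilon(\tau)=s$. Suppose $\epsilon(\tau')=s_{h_0}$ with $h_0\in H(M)$. Then
the class of $h_0$ contains some $h\in\Omega(F)$, and $\GG_h\simeq G^\red$.
\end{lemma}

\begin{proof}
Let $T$ be a maximal torus of $G$, and take $h=th_0$ with $t\in T(M)$. Then
$ss_h=\tau(t)\,\tau\tau'(t)^{-1}\epsilon(\tau\tau')$, so
\[
c_h=\tau(Nt)\,(Nt)^{-1},\qquad\text{where }Nt=t\,\rho(t)\,\rho^2(t).
\]
Thus $X_h\in(\Lie T)\otimes M$. It is fixed by $s$, $s_h$ and $t$, hence by
$\epsilon(S_3)$, so it lies in $\Lie T$.

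Over $\Fbar$, each component of $c_h$ takes every value in $T$ as $t$ varies.
So $X_h$ is regular for $t$ in a dense open subset of $R_{M/F}(T_M)$. Every
torus is a quotient of a quasi-trivial one, so this subset contains an
$R$-trivial point $t$. For that choice, $\eta_h=\res\cl(G,X_h)$ and
$\GG_h=G[9\cl(G,X_h)]$.
\end{proof}

\begin{thm}
\label{thm:strong}
Every stable form over $L$ is the scalar extension of a strongly reduced form
over $F$, which is unique up to isomorphism.
\end{thm}

\begin{proof}
After scalar extension to $\Fbar$, the group $\mathcal A$ becomes
$G_0(\Fbar)^6\rtimes S_3$, and all involutions over a given transposition are
conjugate under $G_0(\Fbar)^6$. The computation in Lemma~\ref{lem:special}
then shows that $\Omega$ is nonempty. Since $R_{M/F}(H)$ is unirational,
$\Omega$ has an $F$-point. Existence follows from Lemma~\ref{lem:family}.

For uniqueness, let $G$ and $G'$ be forms with $G_L=G_1=G'_L$, and let
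$\epsilon$, $\epsilon'$ be their sections. Take $s'=\epsilon(\tau')$ and write
$\epsilon'(\rho)=z\,\epsilon(\rho)$ with $z\in H(M)$. Then
$\epsilon'(\tau')=s_z$. By Lemmas~\ref{lem:family} and~\ref{lem:special}, the
fiber of $\GG$ is $G^\red$ on the class of~$1$ and $G'^{\,\red}$ on the class
of $z$.

By Lemma~\ref{lem:R}, $H(M)/R$ is an $\mathbb F_2[S_3]$-module, which we write
additively. From $\epsilon'(\rho)^3=1$ we get $(1+\rho+\rho^2)[z]=0$. Hence
\[
[z]=(\rho+\rho^2)[z]=(1+\tau)(1+\tau')[z]+(1+\tau')(1+\tau)[z].
\]
Lemma~\ref{lem:R} and its conjugate under $\epsilon(\rho)$ now give
$[z]=[a]+[b]$, where $a\in H(M)$ commutes with $s$ and $b\in H(M)$ commutes
with $s'$.

Take an $R$-trivial $h\in\Omega(F)$. Then $ahb$ is in the class of $z$, and
$X_{ahb}=\Ad(a)X_h$ with $a\in G_1(L)$. So $\eta_{ahb}=\eta_h$, and therefore
$G'^{\,\red}\simeq G^\red$. If $G$ and $G'$ are strongly reduced, this says
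$G\simeq G'$.
\end{proof}

\section{A Klein four-group in $\mathsf E_7$}
\label{sec:E7}

The aim of this section is Theorem~\ref{thm:quadratic}: if $G$ is reduced,
then $G^\red$ has a Chevalley involution over a quadratic extension. We first
embed $\Lie G$ in a Lie algebra of type $\mathsf E_7$ that has rational long
root vectors. We then compute the relations among the components of such a
vector, and read them as a point of a cubic surface.

\subsection{The grading}

Over $\mathbb Q$, the split Lie algebra of type $\mathsf E_7$ can be written
as $\fh_0=\fsl(V_1)\oplus\bigwedge^4V_1$. Let $a_1$ be the involution that
defines this grading. Let $a_2$ act as minus the adjoint on $\fsl(V_1)$ and as
the Hodge star on $\bigwedge^4V_1$, and put $a_3=a_1a_2$. The four-group
$\mathsf V=\{1,a_1,a_2,a_3\}$ gives a decomposition
\[
\fh_0=\fg_0\oplus\fm_1\oplus\fm_2\oplus\fm_3,
\]
where $\fg_0\oplus\fm_k$ is the fixed algebra of $a_k$. The normalizer $N$ of
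$\mathsf V$ in $\Aut\fh_0$ is the subgroup $(2^2\times\mathsf D_4).S_3$ of
\cite{CLSS}. It fits into an exact sequence
\[
1\to\mathsf V\to N\to\Aut\fg_0\to1,
\]
and it permutes the $a_k$ as $\Aut\fg_0$ permutes the $V_k$.

Consequently, over an algebraic closure, the identification
$\fg_0=\fso(V_k)$ extends to an isomorphism
\begin{equation}
\label{eq:sl}
\fg_0\oplus\fm_k\simeq\fsl(V_k),
\end{equation}
which maps $\fm_k$ onto the symmetric operators of trace zero. By Schur's
lemma, this extension is unique up to a sign on $\fm_k$.

\subsection{Isotropic twists}

We number the simple roots as in Bourbaki. The parabolic subgroups of
type~$1$ are the stabilizers of the lines spanned by long root vectors. Those
of type~$7$ are the stabilizers of the highest weight lines in the
$56$-dimensional representation $W$.

\begin{prop}
\label{prop:isotropic}
Let $G$ be a form over $F$. Its $\Aut\fg_0$-torsor lifts to an $N$-torsor for
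which the twisted Lie algebra $\fh$ has a parabolic subalgebra of type~$7$.
If $G$ is reduced, then $\fh$ also has one of type~$1$.
\end{prop}

\begin{proof}
As an $\fsl(V_1)$-module, $W=\bigwedge^2V_1\oplus\bigwedge^2V_1^*$. So as a
$\fg_0$-module, $W=\fg_0\otimes U$ with $\dim U=2$. The group $N$ preserves
the Segre variety $\mathbb P(\fg_0)\times\mathbb P(U)$ and acts on each
factor. The element $a_1$ acts on the two summands of $W$ by opposite
scalars. As the $a_k$ are conjugate, $\mathsf V$ acts faithfully on
$\mathbb P(U)$.

Let $Q$ be the quartic invariant of $W$. By Cartan's formula, its restriction
to $\bigwedge^2V_1$ is a nonzero multiple of the pfaffian. So for general
$y\in\fg_0$, the equation $Q(y\otimes u)=0$ defines a $\mathsf V$-stable
divisor $D_y$ of degree~$4$ on $\mathbb P(U)$.

Such a divisor is either a free orbit or one of the six divisors $D_k+D_l$,
where $D_k$ is the pair of fixed points of $a_k$. None of these six is
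$N$-stable, whereas $y\mapsto D_y$ is equivariant and $\fg_0$ is irreducible.
Hence $D_y$ is a free orbit for all $y$ in a dense $N$-stable open subset
$\fg_0'$. The variety
\[
Z=\{(y,u)\in\fg_0'\times\mathbb P(U)\mid u\in D_y\}
\]
is then an $N$-equivariant $\mathsf V$-torsor over $\fg_0'$.

Since the zeros are simple, $Z$ maps to the smooth locus of the hypersurface
$Q=0$. This hypersurface is the projective dual of the closed orbit
$Y\subset\mathbb P(W^*)\simeq\mathbb P(W)$; see \cite{LM}. The Gauss map
therefore gives an $N$-equivariant morphism $Z\to Y$.

Let $P$ be the $\Aut\fg_0$-torsor of $G$. A general element of $\Lie G$ is an
equivariant morphism $P\to\fg_0'$. The fiber product $P\times_{\fg_0'}Z$ is an
$N$-torsor that lifts $P$ and maps equivariantly to $Y$. The corresponding
twist of $Y$ thus has an $F$-point. This proves the first claim.

By \cite{Ti1}, the only Tits index with vertex~$7$ circled and vertex~$1$ not
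circled is $\mathsf E_{7,1}^{78}$. Its anisotropic kernel is the group of norm
isometries of an Albert division algebra \cite{Ti1,Ti2}. Such an algebra
remains a division algebra over every extension of degree prime to~$3$, by
\cite[(40.8)]{BoI}, so the rank stays equal to~$1$ over these extensions. If
$G$ is reduced, however, the subalgebra $\Lie G\subset\fh$ has rank~$2$ over
one of them.
\end{proof}

\subsection{Long root vectors}
\label{subsec:root}

In this subsection we work over an algebraic closure; all the polynomials are
defined over $\mathbb Q$. Let $\ft\subset\fg_0$ be a split Cartan subalgebra,
and let $\pm\ell_1,\dots,\pm\ell_4$ be the weights of $V_1$. Put
\[
m_1=\ell_1+\ell_2,\qquad m_2=\ell_1-\ell_2,\qquad
m_3=\ell_3+\ell_4,\qquad m_4=\ell_3-\ell_4.
\]
Attach to $k=1,2,3$ the partitions $12|34$, $13|24$, $14|23$. We number $V_2$
and $V_3$ so that the doubled weights of $V_k$ are the $\pm m_a\pm m_b$ with
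$\{a,b\}$ a block of the $k$-th partition.

For $X\in\fg_0$, let $P_k(u)$ be the quartic polynomial with
$P_k(t^2)=\det(t-X\mid V_k)$. Let $n(X)$ and $\Pf(X)$ be the invariants that
restrict to $\frac12\sum\ell_i^2$ and $\ell_1\ell_2\ell_3\ell_4$ on $\ft$. If
the $k$-th partition is $1a|bc$, put
$\gamma_k=\frac18(m_1^2+m_a^2-m_b^2-m_c^2)$. Explicitly,
\[
\gamma_1=\tfrac14(\ell_1^2+\ell_2^2-\ell_3^2-\ell_4^2),\qquad
\gamma_2=\tfrac12(\ell_1\ell_2+\ell_3\ell_4),\qquad
\gamma_3=\tfrac12(\ell_1\ell_2-\ell_3\ell_4).
\]
For $X\in\ft$ and $u_1+u_2+u_3=n(X)$, define
\[
\Phi(X;u_1,u_2,u_3)=-4\det
\begin{pmatrix}
u_1&\gamma_3&\gamma_2\\ \gamma_3&u_2&\gamma_1\\ \gamma_2&\gamma_1&u_3
\end{pmatrix}.
\]

\begin{lemma}
\label{lem:Phi}
When $u_1+u_2+u_3=n(X)$, we have
\begin{equation}
\label{eq:conic}
\bigl(u_1(u_2-u_3)+\Pf(X)\bigr)^2-u_1\Phi=P_1(u_1).
\end{equation}
The function $\Phi$ extends to all $X\in\fg_0$, and it is invariant under
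$\Aut\fg_0$ acting simultaneously on $X$ and on the indices of the $u_k$.
\end{lemma}

\begin{proof}
Put $\alpha=u_1u_2-\gamma_3^2$, $\beta=u_1u_3-\gamma_2^2$ and
$\delta=u_1\gamma_1-\gamma_2\gamma_3$. The Schur complement formula gives
$-u_1\Phi=4(\alpha\beta-\delta^2)$, and
$\alpha-\beta=u_1(u_2-u_3)+\Pf(X)$. So the left side of \eqref{eq:conic} is
$(\alpha+\beta)^2-4\delta^2$. Substituting $u_2+u_3=n(X)-u_1$, we find
\[
\alpha+\beta+2\delta=-(u_1-\ell_1^2)(u_1-\ell_2^2),\qquad
\alpha+\beta-2\delta=-(u_1-\ell_3^2)(u_1-\ell_4^2).
\]
This proves \eqref{eq:conic}.

That equation shows that $\Phi$ is invariant under the Weyl group, so $\Phi$
extends to $\fg_0$. The permutations of $m_2,m_3,m_4$ preserve the roots of
$\fg_0$ and represent all the outer classes. They permute the $\gamma_k$ as
they permute the $V_k$, so the determinant is invariant under them.
\end{proof}

Let $\OO\subset\fh_0$ be the orbit of long root vectors, which has
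dimension~$34$. Write $e\in\OO$ as $e=X+j_1+j_2+j_3$ with $X\in\fg_0$ and
$j_k\in\fm_k$. Using \eqref{eq:sl} and the Killing form $B$ of $\fh_0$, put
\[
u_k(e)=\tfrac18\tr_{V_k}\bigl((X+j_k)^2\bigr),\qquad
\zeta(e)=B\bigl(a_1e,[a_2e,a_3e]\bigr).
\]
The group $N$ permutes the $u_k$ and multiplies $\zeta$ by the sign of the
permutation.

\begin{prop}
\label{prop:root}
There is a nonzero rational multiple $z$ of $\zeta$ such that the following
hold for all $e$ in a dense open subset of $\OO$, where $u_k=u_k(e)$:
\begin{enumerate}
\item[(a)] $X$ has eight distinct eigenvalues on each $V_k$, and
$u_kP_k(u_k)\neq0$;
\item[(b)] $j_1X=-Xj_1$ and $j_1^2=u_1-X^2$ in $\End V_1$;
\item[(c)] $u_1+u_2+u_3=n(X)$ and $z(e)^2=\Phi(X;u_1,u_2,u_3)$.
\end{enumerate}
\end{prop}

\begin{proof}
\emph{Step 1: reduction to a subalgebra.} For each weight $\mu$ of $V_k$, the
weight $2\mu$ occurs exactly once in $\fh_0$, namely in $\fm_k$. Under
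\eqref{eq:sl}, the weight vector is the rank-one operator that maps the line
of weight $-\mu$ to the line of weight $\mu$. It is a root vector of
$\fsl(V_k)$, so it lies in $\OO$.

These $24$ weight spaces and $\ft$ span a subalgebra $\fd$. It is split
semisimple over $\mathbb Q$, with roots $\pm m_a\pm m_b$. Identify $\fd$ with
$\fso(V')$, where $V'$ is a sum of four hyperbolic planes and $\ft$ has weights
$\pm m_a$ on the $a$-th plane. Then $a_k$ acts on $\fd$ as conjugation by the
operator $A_k$ that is $1$ on the block of the $k$-th partition containing the
first plane, and $-1$ on the other block.

Let $b$ be the polar form of $V'$. The orbit $\OO'\subset\OO$ of long root
vectors of $\fd$ has dimension~$10$. It consists of the operators
\[
e=x\wedge y\colon v\mapsto b(y,v)x-b(x,v)y,
\]
where $x$ and $y$ span a totally isotropic plane. Let $q_a(S,T)$ be the value
of the $a$-th hyperbolic form on $Sx+Ty$. These are binary quadratic forms
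with $q_1+q_2+q_3+q_4=0$. By factoring, one sees that a general quadruple
with sum zero occurs.

The discriminant is a quadratic form on the space of binary forms. For any
$x',y'$, the trace of $(x'\wedge y')^2$ is twice the discriminant of the
binary form defined by $x',y'$. In particular $m_a(X)^2=\disc q_a$, so $X$ is
a general element of $\ft$ when $e$ is general in $\OO'$. An element of $G_0$
that moves such an $e$ into $\OO'$ normalizes $\ft$. Hence $G_0\cdot\OO'$ has
dimension $24+10=34$ and is dense in $\OO$. All the assertions are
$G_0$-invariant, so we may assume $e\in\OO'$.

\emph{Step 2: the squares.} Put $w_k=\frac12(q_1+q_{k+1})$, so that
\[
q_1=w_1+w_2+w_3,\quad q_2=w_1-w_2-w_3,\quad
q_3=-w_1+w_2-w_3,\quad q_4=-w_1-w_2+w_3.
\]
The operator $j_1$ exchanges the lines of weights $\pm\ell_i$ in $V_1$, so it
anticommutes with $X$. The element $X+j_1$ is the projection of $e$ to
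$\fso_4\oplus\fso_4=\fsl_2^4$. Its square acts on the plane of weights
$\pm\ell_i$ by a scalar $\nu_i$.

Let $e'$ be its component in the first $\fso_4$. Restricting to $\ft$, we see
that $\nu_1-\nu_2$ is the pfaffian of $e'$ and that
$\nu_1+\nu_2=\frac14\tr(e'^2)$. Since $e'$ has the form $x'\wedge y'$, its
pfaffian is zero. So $\nu_1=\nu_2=\frac14\disc(q_1+q_2)=\disc w_1$, and
likewise $\nu_3=\nu_4=\frac14\disc(q_3+q_4)=\disc w_1$. This proves (b). By
symmetry, $u_k=\disc w_k$ for each $k$.

\emph{Step 3: the Gram determinant.} The four equations $m_a^2=\disc q_a$ now
say that $\sum u_k=n(X)$, and that the matrix defining $\Phi$ is the Gram
matrix of $w_1,w_2,w_3$ for the form $\disc$. In the basis $S^2,ST,T^2$ this
form has determinant $-4$. Hence $\Phi=16\det(w_1,w_2,w_3)^2$. As the $w_k$
are general, $(X,u_1,u_2,u_3)$ is general subject to $\sum u_k=n(X)$, and (a)
follows.

Finally, $\zeta(e)$ is a nonzero rational multiple of
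$\tr(eA_3\,eA_1\,eA_2)$. On the plane spanned by $x$ and $y$, the operator
$eA_k$ is the element of $\fsl_2$ attached to the binary form $4w_k$. The
trace of a triple product on $\fsl_2$ is a nonzero alternating form. So
$4\det(w_1,w_2,w_3)$ is a fixed nonzero rational multiple $z$ of $\zeta$, and
(c) follows.
\end{proof}

\subsection{Asymptotic lines}

\begin{thm}
\label{thm:quadratic}
If $G$ is reduced, then $G^\red$ has a Chevalley involution over an extension
of $F$ of degree at most~$2$.
\end{thm}

\begin{proof}
Let $\fh$ be as in Proposition~\ref{prop:isotropic}. Its variety of parabolic
subalgebras of type~$1$ has an $F$-point, so it is rational. Hence $\fh$
contains a long root vector $e=X+j_1+j_2+j_3$ over $F$ that satisfies the
conclusions of Proposition~\ref{prop:root}. Its component $X$ is a regular
element of $\Lie G$.

\emph{Step 1: the quadratic extension.} Let $\mathbb A$ be the affine
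$3$-space of all $(u_1,u_2,u_3,z)$ with $\sum u_k=n(X)$. Give it the
$F$-structure in which $\Gal(\Fbar/F)$ permutes the $u_k$ like the embeddings
of $L$ and multiplies $z$ by the sign of the permutation. By
Lemma~\ref{lem:Phi}, the cubic polynomial
\[
\Psi=z^2-\Phi(X;u_1,u_2,u_3)
\]
is defined over $F$. It vanishes at the $F$-point
$p=(u_1(e),u_2(e),u_3(e),z(e))$.

Over an extension $K$ of degree at most~$2$, there is a nonzero vector $v$ on
which the linear and quadratic terms of $\Psi$ at $p$ both vanish. Writing
$v_k$ for its $u_k$-coordinate, we get
\[
\Psi(p+tv)=4v_1v_2v_3\,t^3.
\]
If some $v_k$ were zero, the line $p+tv$ would lie in the section of $\Psi=0$
by the plane $u_k=u_k(e)$. But this section is a smooth conic, by
\eqref{eq:conic}, its conjugates under $S_3$, and
Proposition~\ref{prop:root}(a). So all the $v_k$ are nonzero.

\emph{Step 2: a norm identity.} Embed $L$ in $\Fbar$ by the index~$1$, and put
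$K'=KL$. Then $u=u_1$ is a coordinate on the line, defined over $K'$. Express
$z$ and $A=u_1(u_2-u_3)+\Pf(X)$ along the line as polynomials $z(u)$ and
$A(u)$.

A Galois automorphism that exchanges the indices $2$ and~$3$ changes the signs
of $u_2-u_3$, $\Pf(X)$ and $z$. So if $d$ is a square root of the discriminant
of $L$, the polynomials $dA(u)$ and $dz(u)$ have coefficients in $K'$. Put
$u_0=u_1(e)\in L$. By \eqref{eq:conic},
\[
A(u)^2-u\,z(u)^2=P_1(u)-u\Psi=P_1(u)+\lambda\,u\,(u-u_0)^3
\]
for some $\lambda\in K'^\times$.

View $X$ as a skew element of $E\otimes_LK'$, and substitute $X^2$ for $u$.
Since $P_1(X^2)=0$, the element $y=dA(X^2)+X\,dz(X^2)$ of $K'[X]$ satisfies
\[
\sigma(y)y=d^2\lambda\,X^2(X^2-u_0)^3.
\]
By Proposition~\ref{prop:root}(a), $X$ and $X^2-u_0$ are invertible. The
element $y'=yX^{-1}(X^2-u_0)^{-2}$ then satisfies
$\sigma(y')y'=d^2\lambda\,(u_0-X^2)^{-1}$.

\emph{Step 3: the involution.} Put $\theta=j_1y'\in E\otimes_L\Fbar$. By
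Proposition~\ref{prop:root}(b), $\theta$ is symmetric, it anticommutes with
$X$, and $\theta^2=d^2\lambda$. So it is a similitude. It is proper, because
it differs from a point of $C(G,X)$ by a similitude that commutes with $X$,
and $X$ has eight distinct eigenvalues.

Since \eqref{eq:sl} is unique up to sign, $\Gal(\Fbar/K')$ fixes $j_1$ up to
sign. Hence $\theta$ defines a $K'$-point of $C(G,X)$. By
Lemma~\ref{lem:chev}, $2\cl(G,X)$ dies over $K'$, so $6\cl(G,X)$ dies over
$K$. The form $G^\red$ has a regular element $X'$ with class $9\cl(G,X)$. The
torsor $C(G^\red,X')$ has class $18\cl(G,X)$, so it has a $K$-point.
\end{proof}

\section{The classification}
\label{sec:class}

We now combine the two preceding sections and remove the hypothesis on the
characteristic. We then restate the result for algebras with quadratic pair
and derive some consequences.

\subsection{Reduced forms}

\begin{thm}
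\label{thm:equiv}
Assume $\charac F=0$. The following conditions on a form $G$ are equivalent:
\begin{enumerate}
\item[(i)] $G$ is reduced;
\item[(ii)] $G$ has a Chevalley involution over an extension of degree at
most~$2$;
\item[(iii)] $G$ is strongly reduced.
\end{enumerate}
\end{thm}

\begin{proof}
Proposition~\ref{prop:intersect} and Lemma~\ref{lem:exp} give
(ii)~$\Rightarrow$~(iii)~$\Rightarrow$~(i).

Assume (i). By Theorem~\ref{thm:quadratic}, $G^\red$ has a Chevalley
involution over an extension $F_1$ of degree at most~$2$. Applying
Proposition~\ref{prop:g3}(c) over $F_1$, we obtain a tower
\[
F=F_0\subset F_1\subset\dots\subset F_r,\qquad[F_{i+1}:F_i]\le2,
\]
such that $G$ and $G^\red$ are both quasi-split over $F_r$. We show by
descending induction that they are isomorphic over every $F_i$.

Suppose they are isomorphic over $F_{i+1}$. This field contains $F_1$, so $G$
has a Chevalley involution over it. By Proposition~\ref{prop:intersect},
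$G_{F_i}$ is strongly reduced. So is $(G^\red)_{F_i}$, and the two forms agree
over $L\otimes F_i$. They are isomorphic by Theorem~\ref{thm:strong}.

For $i=0$ we get $G\simeq G^\red$, which gives (ii).
\end{proof}

\begin{thm}
\label{thm:main}
Let $L/F$ be a separable cubic extension of fields of any characteristic.
Scalar extension $\TT(F)\to\TT(L)$ maps the set of reduced forms bijectively
onto the set of stable forms.
\end{thm}

\begin{proof}
In characteristic zero, this follows from Theorems~\ref{thm:strong}
and~\ref{thm:equiv}.

Otherwise, let $O$ be a complete discrete valuation ring with residue field
$F$ and fraction field $K$ of characteristic zero. Lift $L$ to an \'etale
$O$-algebra $O_L$ with fraction field $K_L$, and lift $\Gqs$ accordingly. The
map $\TT(O)\to\TT(F)$ is bijective by Hensel's lemma. The map
$\TT(O)\to\TT(K)$ is injective by the Grothendieck--Serre conjecture for
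discrete valuation rings, proved by Nisnevich; see \cite{Guo}. Both statements
also hold for finite \'etale $O$-algebras.

A form over $O$ has reduced generic fiber if and only if it has reduced
special fiber. Indeed, its scheme of Borel subgroups is smooth and proper.
Moreover, every finite extension of $F$ is the residue extension of an
extension of $K$ of the same degree, and residue degrees divide degrees.

Two reduced forms over $F$ that agree over $L$ thus lift to reduced forms over
$K$ that agree over $K_L$. The lifts are isomorphic over $K$, hence over $O$.
This proves injectivity.

The trivial form over $L$ comes from $\Gqs$. A nontrivial stable form over $L$
lifts to a nontrivial stable form over $K_L$, which comes from a reduced form
$G$ over $K$. By Lemma~\ref{lem:local}, $G$ extends to $O$. Its special fiber
is the required reduced form over $F$.
\end{proof}

\subsection{Algebras with quadratic pair}

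A form over $L$ is an algebra with quadratic pair $(E,\sigma,f)$ of
degree~$8$, together with an $L$-isomorphism between $M$ and the center of its
Clifford algebra $C$. The algebra $C$ carries a canonical quadratic pair
\cite{DQM}. The fundamental relations \cite[(9.14)]{BoI} read
\begin{equation}
\label{eq:fund}
2[C]=0,\qquad\cores_{M/L}[C]=[E].
\end{equation}
Over $M$, the form becomes a trialitarian triple
$\mathfrak T=(E_M,\,C,\,{}^\tau C)$. Let $\partial$ be the shift operator of
\cite[\S3.3]{BT}. With a suitable choice of the $3$-cycle $\rho$, which we fix,
stability means $\partial\mathfrak T\simeq{}^\rho\mathfrak T$.

\begin{thm}
\label{thm:algebras}
Let $F$ be an arbitrary field.
\begin{enumerate}
\item[(a)] Two reduced forms over $F$ are isomorphic if and only if their
underlying algebras with quadratic pair are isomorphic over $L$.
\item[(b)] An algebra with quadratic pair $(E,\sigma,f)$ of degree~$8$ over
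$L$ underlies a form over $F$ if and only if the center of $C$ can be
identified with $M$ in such a way that $C\simeq{}^\rho(E_M)$ as $M$-algebras
with quadratic pair. It then underlies a reduced form.
\end{enumerate}
\end{thm}

\begin{proof}
(a) Suppose $(E,\sigma,f)\simeq(E',\sigma',f')$. If the isomorphism respects
the identifications of the Clifford centers with $M$, then
Theorem~\ref{thm:main} applies. If it does not, then $C\simeq{}^\tau C'$.
Stability gives $C\simeq{}^\rho(E_M)\simeq C'$, so $[C]={}^\tau[C]$. By
\eqref{eq:fund}, $E_M$ is split. Hence $C$ is split, and so is $E$. Composing
the isomorphism with a reflection, we are back in the first case.

(b) The condition is necessary by stability. Conversely, it gives an
isomorphism between the first components of $\partial\mathfrak T$ and
${}^\rho\mathfrak T$. If this isomorphism preserves the labels of the two
Clifford components, it extends to the triples, by \cite[\S3.3]{BT}.

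If it exchanges the labels, then ${}^\rho C\simeq E_M$. The class $[E_M]$ is
then fixed by $\rho^2$, hence by $\rho$, so $[C]=[E_M]$. By \eqref{eq:fund},
${}^\tau[C]=0$. So $C$ is split, and a reflection corrects the labels. In both
cases the form is stable, and Theorem~\ref{thm:main} applies.
\end{proof}

\subsection{Applications}

The first corollary is immediate from Theorem~\ref{thm:algebras} and
Proposition~\ref{prop:g3}(a).

\begin{corol}
\label{cor:model}
Every form has the same underlying algebra with quadratic pair as exactly one
reduced form. If $H^3(F,\mathbb Q_3/\mathbb Z_3(2))=0$, then all forms over
$F$ are classified by their underlying algebras with quadratic pair.
\end{corol}

\begin{corol}
Assume $\charac F\ne2$, and let $G$ be a reduced form. A $G$-torsor with a
zero-cycle of degree~$1$ is trivial.
\end{corol}

\begin{proof}
The twisted form $G'$ is isomorphic to $G$ over an extension of degree prime
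to~$3$, so it is reduced. The torsor is trivial over $L$, because the
statement holds for adjoint groups of classical type \cite{Bl}. By
Theorem~\ref{thm:main}, $G'\simeq G$ as forms. This means that the torsor is
trivial.
\end{proof}

\begin{corol}
\label{cor:serre}
Let $F$ be a perfect field of cohomological dimension at most~$2$, and let
$\widetilde G$ be a simply connected group of type ${}^3\mathsf D_4$ or
${}^6\mathsf D_4$ over $F$. Then $H^1(F,\widetilde G)=1$.
\end{corol}

\begin{proof}
Let $L$ be the cubic extension of $\widetilde G$, let $G$ be its adjoint
group, and let $\xi\in H^1(F,\widetilde G)$. The group $\widetilde G_L$ is
classical, so $\xi_L=1$ by Bayer-Fluckiger--Parimala \cite{BP}. Every form
over $F$ is reduced, so the image of $\xi$ in $H^1(F,G)$ is trivial by
Theorem~\ref{thm:main}. Hence $\xi$ comes from the center $Z$ of
$\widetilde G$. Gille has shown that over such a field the map
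$H^1(F,Z)\to H^1(F,\widetilde G)$ is trivial for every semisimple simply
connected group \cite{Gi1,Gi2}. Therefore $\xi=1$.
\end{proof}

\begin{thebibliography}{99}

\bibitem{Al}
B. N. Allison, Lie algebras of type $D_4$ over number fields,
\emph{Pacific J. Math.} \textbf{156} (1992), 209--250.

\bibitem{BT}
D. Barry and J.-P. Tignol, Trialitarian triples, arXiv:2301.10130.

\bibitem{BP}
E. Bayer-Fluckiger and R. Parimala, Galois cohomology of the classical groups
over fields of cohomological dimension $\le2$, \emph{Invent. Math.}
\textbf{122} (1995), 195--229.

\bibitem{BGT}
K. J. Becher, N. Grenier-Boley and J.-P. Tignol, Involutions and stable
subalgebras, \emph{J. Algebra} \textbf{493} (2018), 381--409.

\bibitem{BQ}
F. K. Bing\"ol and A. Qu\'eguiner-Mathieu, Triality over fields with $I^3=0$,
arXiv:2312.10442.

\bibitem{Bl}
J. Black, Zero cycles of degree one on principal homogeneous spaces,
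\emph{J. Algebra} \textbf{334} (2011), 232--246.

\bibitem{BrT}
F. Bruhat and J. Tits, Groupes r\'eductifs sur un corps local II,
\emph{Publ. Math. IH\'ES} \textbf{60} (1984), 5--184.

\bibitem{Ch}
V. Chernousov, The kernel of the Rost invariant, Serre's conjecture II and the
Hasse principle for quasi-split groups ${}^{3,6}D_4$, $E_6$, $E_7$,
\emph{Math. Ann.} \textbf{326} (2003), 297--330.

\bibitem{CLSS}
A. M. Cohen, M. W. Liebeck, J. Saxl and G. M. Seitz, The local maximal
subgroups of exceptional groups of Lie type, finite and algebraic,
\emph{Proc. London Math. Soc.} (3) \textbf{64} (1992), 21--48.

\bibitem{DQM}
A. Dolphin and A. Qu\'eguiner-Mathieu, The canonical quadratic pair on a
Clifford algebra and triality, \emph{Israel J. Math.} \textbf{242} (2021),
171--213.

\bibitem{Ga1}
S. Garibaldi, Isotropic trialitarian algebraic groups, \emph{J. Algebra}
\textbf{210} (1998), 385--418.

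\bibitem{Ga2}
S. Garibaldi, The Rost invariant has zero kernel for quasi-split trialitarian
groups, arXiv:1004.0663.

\bibitem{Gi1}
P. Gille, Cohomologie galoisienne des groupes quasi-d\'eploy\'es sur des corps
de dimension cohomologique $\le2$, \emph{Compositio Math.} \textbf{125}
(2001), 283--325.

\bibitem{Gi2}
P. Gille, \emph{Groupes alg\'ebriques semi-simples en dimension cohomologique
$\le2$}, Lecture Notes in Math. 2238, Springer, 2019.

\bibitem{Guo}
N. Guo, The Grothendieck--Serre conjecture over semilocal Dedekind rings,
\emph{Transform. Groups} \textbf{27} (2022), 897--917.

\bibitem{BoI}
M.-A. Knus, A. Merkurjev, M. Rost and J.-P. Tignol, \emph{The book of
involutions}, Colloquium Publications 44, Amer. Math. Soc., 1998.

\bibitem{KT}
M.-A. Knus and J.-P. Tignol, Triality and algebraic groups of type ${}^3D_4$,
\emph{Doc. Math.}, Extra Vol. Merkurjev (2015); arXiv:1409.1718.

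\bibitem{Kos}
B. Kostant, Lie group representations on polynomial rings,
\emph{Amer. J. Math.} \textbf{85} (1963), 327--404.

\bibitem{Kot}
R. E. Kottwitz, Rational conjugacy classes in reductive groups,
\emph{Duke Math. J.} \textbf{49} (1982), 785--806.

\bibitem{LM}
J. M. Landsberg and L. Manivel, The projective geometry of Freudenthal's magic
square, \emph{J. Algebra} \textbf{239} (2001), 477--512.

\bibitem{Me}
A. S. Merkurjev, $R$-equivalence and rationality problem for semisimple
adjoint classical algebraic groups, \emph{Publ. Math. IH\'ES} \textbf{84}
(1996), 189--213.

\bibitem{PR}
H. P. Petersson and M. L. Racine, Reduced models of Albert algebras,
\emph{Math. Z.} \textbf{223} (1996), 367--385.

\bibitem{Pr}
G. Prasad, A new approach to unramified descent in Bruhat--Tits theory,
\emph{Amer. J. Math.} \textbf{142} (2020), 215--253.

\bibitem{RR}
M. S. Raghunathan and A. Ramanathan, Principal bundles on the affine line,
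\emph{Proc. Indian Acad. Sci. Math. Sci.} \textbf{93} (1984), 137--145.

\bibitem{Ro}
L. H. Rowen, Central simple algebras, \emph{Israel J. Math.} \textbf{29}
(1978), 285--301.

\bibitem{Ti1}
J. Tits, Classification of algebraic semisimple groups, in \emph{Algebraic
groups and discontinuous subgroups}, Proc. Sympos. Pure Math. 9, Amer. Math.
Soc., 1966, 33--62.

\bibitem{Ti2}
J. Tits, Strongly inner anisotropic forms of simple algebraic groups,
\emph{J. Algebra} \textbf{131} (1990), 648--677.

\end{thebibliography}

\end{document}
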